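\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{teorema}{Theorem}[section]
\newtheorem{propo}[teorema]{Proposition}
\newtheorem{lema}[teorema]{Lemma}
\newtheorem{coro}[teorema]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teorema]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[teorema]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\om}{\omega}
\newcommand{\bo}{{\mathbf 0}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On holomorphic foliations with prescribed multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
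We prove that every germ of holomorphic foliation of codimension $q$ and multiplicity $\nu$, in any ambient dimension, contains a foliation of codimension at most $q+\nu$ defined by holomorphic first integrals. The bound is optimal for all $q$ and $\nu$. When $q+\nu\leq 3$, the germ is a pull-back from a normal space of dimension at most $q+\nu$. We also reduce the analytic classification of nilpotent germs of codimension one, asked for by Cano and Cerveau, to that of plane foliations and of functions, and we prove a singular Frobenius theorem for forms that need not be decomposable.
\end{abstract}

\maketitle

\section{Preliminaries and statement of the results}

This paper has two aims. The first is to bound the number of variables on which a singular holomorphic foliation really depends, using only its codimension and its multiplicity. The second is to classify analytically the germs of nilpotent type in every dimension. We begin with the definitions and a short account of what is known.

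A germ $\FF$ of holomorphic foliation of codimension $q$ on $(\CC^n,\bo)$, with $1\leq q<n$, is given by a holomorphic $q$-form $\om$ with two properties. Its zero set $\Sing\FF$ has codimension at least two, and near any other point $\om$ is a unit times $dG_1\wedge\dots\wedge dG_q$ for some submersion $G$. A vector field $V$ is \emph{tangent} to $\FF$ if $i_V\om=0$. Write
$$\om=\om_\nu+\om_{\nu+1}+\cdots,\qquad \om_\nu\neq0,$$
where the coefficients of $\om_j$ are homogeneous of degree $j$. The integer $\nu$ is the \emph{multiplicity} of $\FF$. We call $\FF$ \emph{radial} if $i_R\om_\nu=0$, where $R=\sum z_i\partial/\partial z_i$.

\begin{defin}
A holomorphic map $f=(f_1,\dots,f_k):(\CC^n,\bo)\to(\CC^k,\bo)$ is \emph{subordinate} to $\FF$ if $df_1\wedge\dots\wedge df_k\not\equiv0$ and every vector field that kills $f_1,\dots,f_k$ is tangent to $\FF$. Equivalently,
$$\om=\sum a_{i_1\dots i_q}\,df_{i_1}\wedge\dots\wedge df_{i_q}$$
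with meromorphic coefficients.
\end{defin}

In this situation the leaves of $\FF$ are foliated, off the critical set of $f$, by the level sets of $f$. The identity is always subordinate, and the problem is to make $k$ small.

If $\nu=0$, Frobenius' theorem gives $k=q$. If $d\om(\bo)\neq0$, the foliation is a cylinder over a foliation by curves of $(\CC^{q+1},\bo)$, by Kupka \cite{Ku} and de Medeiros \cite{Me}. Malgrange \cite{Ma1,Ma2} obtains $k=q$ when $\om$ is a product of holomorphic 1-forms and $\codim\Sing\FF\geq3$.

The simplest case left open by these results is the \emph{nilpotent} one, where $q=1$ and $\om_1=w\,dw$ for a coordinate $w$. In dimension two its analytic classification has been studied in depth, see \cite{CM,Mez,BMS,St}. Cano and Cerveau \cite[Problem (5)]{CC} asked for the classification of the non-dicritical nilpotent germs in dimension three. Loray \cite{Lo} proved a preparation theorem in codimension one, and deduced that non-radial germs with $q=\nu=1$ are pull-backs of plane foliations. Fern\'andez-S\'anchez, Mozo and Neciosup \cite{FMN} used it to obtain a pre-normal form for foliations with a cuspidal separatrix, and observed that their leaves carry a foliation with a holomorphic first integral. See also \cite{GN}. Analytic classifications are given in dimension three for certain quasi-ordinary and quasi-homogeneous separatrices \cite{FM,FMN2}.

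We know of no general bound for $k$ when $\nu\geq2$. Our main result gives the exact one, with no hypothesis on the singular set, the separatrices or the dicritical components.

\begin{teorema}\label{principal}
Every germ of holomorphic foliation of codimension $q$ and multiplicity $\nu$ has a subordinate map $f:(\CC^n,\bo)\to(\CC^k,\bo)$ with
$$k\leq q+\nu .$$
For every $q\geq1$ and $\nu\geq1$ there are germs with no subordinate map for $k<q+\nu$.
\end{teorema}

There is a global counterpart. By Araujo and Druel \cite{AD}, a foliation of codimension $q$ and degree $d$ on $\PP^n$ contains a foliation of codimension at most $q+d$ with algebraic leaves. That result rests on algebraicity criteria which are not available for germs. Our proof starts instead from the idea of Loray \cite{Lo} of completing a small disc to a rational curve. We carry it out in any codimension by solving a nonlinear Riemann--Hilbert problem. The Riemann--Roch theorem on the rational curve then produces tangent vector fields, and the expansion at infinity produces their first integrals.

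The image of a holomorphic map germ need not be analytic, so a subordinate map does not by itself express $\FF$ as a pull-back. We prove this stronger statement for $q+\nu\leq3$, and we do not claim it for $q+\nu\geq4$.

\begin{teorema}\label{pullback}
If $q+\nu\leq3$, then $\FF=\rho^*\GG$, where $\GG$ is a foliation on a normal analytic germ of dimension at most $q+\nu$ and $\rho$ is a dominant holomorphic map.
\end{teorema}

Thus codimension one germs of multiplicity two come from dimension three, and so do codimension two germs with a nonzero linear part. In view of the alternative proposed in \cite{CLLPT} for projective manifolds, one could expect a codimension one germ to come from a surface unless it is transversely projective. Proposition \ref{contraejemplo} shows that this fails for germs, already in multiplicity two.

We turn to the problem of Cano and Cerveau. A \emph{plane model} is a foliation $\GG$ of $(\CC^2,\bo)$ given by a form
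$$(w+b(t))\,dw+d(t^r),\qquad r\geq1,\quad b(0)=0 .$$
It is regular exactly when $r=1$. A biholomorphism is \emph{fibered} if it has the form $(g(t),\psi(t,w))$. Let $\Gamma_\GG$ be the group of the maps $g$ that come from fibered automorphisms of $\GG$. If $f\in\CC\{x_1,\dots,x_{n-1}\}$ vanishes at the origin and is not a power, let $\GG_f$ be the pull-back of $\GG$ by $(x,w)\mapsto(f(x),w)$.

\begin{teorema}\label{clasificacion}
Choose one plane model in each analytic equivalence class.
\begin{enumerate}
\item Every non-radial germ with $q=\nu=1$, in particular every nilpotent germ, is analytically equivalent to some $\GG_f$, for exactly one of the chosen models $\GG$.
\item Two singular germs $\GG_f$ and $\GG_{f'}$ are analytically equivalent if and only if $f'\circ\phi=g\circ f$ for some biholomorphism $\phi$ of $(\CC^{n-1},\bo)$ and some $g\in\Gamma_\GG$.
\end{enumerate}
\end{teorema}

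The existence of the expression $\GG_f$ is Loray's result. What is new is that the pair $(\GG,f)$, up to the stated ambiguity, is a complete invariant, with no restriction on the separatrix. The germ $\GG_f$ is nilpotent exactly when $df(\bo)\neq\bo$ and $\GG$ is nilpotent, or when $\ord f\geq2$ and $r\cdot\ord f\geq3$.

Our last result is a singular Frobenius theorem in which $\om$ is not assumed to be a product of 1-forms.

\begin{teorema}\label{frobenius}
If $\FF$ is not radial and $\codim\Sing\FF>q+\nu$, then
$$\om=U\cdot dG_1\wedge\dots\wedge dG_q$$
for some holomorphic germs $G_1,\dots,G_q$ and some unit $U$.
\end{teorema}

The bound in Theorem \ref{principal} is proved in Section 2. Theorems \ref{pullback}, \ref{clasificacion} and \ref{frobenius} are proved in Sections 3, 4 and 5. Section 6 contains the examples that show optimality.

We will use the factorization theorem of Mattei and Moussu \cite{MM}: if $f$ vanishes at the origin and is not a power, every holomorphic germ $h$ with $dh\wedge df=0$ is a convergent series in $f$.

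\section{Proof of Theorem \ref{principal}}

We use coordinates $(w,y,x)$, where $w$ is a single variable, and we group them into $q$ transverse coordinates $t$ and $n-q$ longitudinal coordinates $s$. There are two cases.
\begin{itemize}
\item[(I)] If $\FF$ is not radial, then $y\in\CC^{q-1}$, $t=(w,y)$ and $s=x$.
\item[(II)] If $\FF$ is radial, then $y\in\CC^q$, $t=y$ and $s=(w,x)$.
\end{itemize}
In both cases $Q$ denotes the coefficient of $dt_1\wedge\dots\wedge dt_q$ in $\om$.

\begin{lema}\label{tapa}
There are coordinates $(w,y,x)$, numbers $0<r_1<r_2$ and a neighbourhood $B$ of the origin in the space of the variables $(y,x)$ with the following properties.
\begin{enumerate}
\item The form $\om$ is defined on $\{|w|<r_2\}\times B$. On the $w$-axis, $Q$ has a zero of order $\nu$ at the origin and no other zero.
\item On $\{r_1<|w|<r_2\}\times B$ the foliation is defined by a submersion $H$ with values in $\CC^q$, of the form
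\begin{align*}
H&=(w,y)+\sum_{j\geq1}h_j(y,x)\,w^{-j}&&\text{in case {\rm (I)}},\\
wH&=y+\sum_{j\geq1}h_j(y,x)\,w^{-j}&&\text{in case {\rm (II)}}.
\end{align*}
The maps $h_j:B\to\CC^q$ are holomorphic and vanish at the origin.
\item The series converge, and $\partial H/\partial t$ is invertible, on $\{|w|>r_1\}\times B$.
\end{enumerate}
\end{lema}

\begin{proof}
Given $r_1<r_2$, let $\WW$ be the Banach algebra of Laurent series $\sum a_jw^j$ with $\sum|a_j|\max(r_1^j,r_2^j)<\infty$. Let $\WW_+$ be the subalgebra of series without negative powers, and $[\,\cdot\,]_+:\WW\to\WW_+$ the projection. If $\Theta(w,z)$ is holomorphic near $\{r_1\leq|w|\leq r_2\}\times\{\bo\}$, Cauchy's inequalities show that $\phi\mapsto\Theta(w,\phi(w))$ is a holomorphic map from a neighbourhood of $0$ in a power of $\WW$ to $\WW$.

\emph{Case} (I). As $i_R\om_\nu\neq0$, we can choose linear coordinates in which $Q$ has order $\nu$ on the $w$-axis. Take $r_2$ so small that $Q$ has no zero on this axis for $0<|w|\leq r_2$. Then $\{x=0\}$ is transverse to $\FF$ along the closed annulus $r_1\leq|w|\leq r_2$ of the axis. So there is a unique map $H$, defined near this annulus, which is constant on the leaves and equal to $(w,y)$ on $\{x=0\}$. Consider the equation
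$$\bigl[H(\phi(w),x)\bigr]_+=(w,y),$$
with unknown $\phi\in\WW_+^q$ near $(w,0)$ and parameters $(y,x)$. For $x=0$ it reads $\phi=(w,y)$. By the implicit function theorem it has a solution $\phi(w;y,x)$, holomorphic in the parameters. The map
$$(w,y,x)\mapsto(\phi(w;y,x),x)$$
is the identity on $\{x=0\}$ and preserves $x$. It is therefore a change of coordinates near any smaller closed disc of the axis, and it does not modify $Q$ on the axis. In the new coordinates $H$ has the form (2).

\emph{Case} (II). Blow up the origin, using linear coordinates $(w,z)$ and the chart $z=wu$. Since $i_R\om$ has order at least $\nu+2$, the pull-back of $\om$ is divisible by $w^{\nu+q}$. The quotient induces on the exceptional divisor $\{w=0\}$ the restriction of $\om_\nu$ to the hyperplane $\{w=1\}$, which is not zero. So, at a generic point of the divisor, the transformed foliation is regular and transverse to the divisor.

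Choose a smooth curve through such a point, contained in a leaf and transverse to the divisor. Its image is a smooth curve, which we take as the $w$-axis. We can split $z=(y,x)$ so that $Q$ has order $\nu$ on this axis. A submersion defining the transformed foliation near the chosen point, and vanishing on the curve, can be written $H=\tilde H(w,y/w,x/w)$, with $\tilde H(w,0,0)=0$. The matrix $A(w)$ of the derivatives of $\tilde H$ with respect to $y/w$ at $(w,0,0)$ is holomorphic and invertible on a closed disc $|w|\leq r_2$. Consider the equation
$$\bigl[w\,\tilde H(w,\phi(w)/w,x/w)\bigr]_+=y,$$
with unknown $\phi\in\WW_+^q$ near $0$. Its linearization at $\phi=0$, $(y,x)=\bo$ is multiplication by $A$, an automorphism of $\WW_+^q$. Hence it has a solution $\phi(w;y,x)$ with
$$\phi(w;0,0)=0,\qquad \partial_y\phi(w;0,0)=A(w)^{-1}.$$
The change of coordinates $(w,y,x)\mapsto(w,\phi(w;y,x),x)$ multiplies $Q$ by a unit on the axis, and gives $H$ the form (2).

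In both cases, $\sum h_jw^{-j}$ is holomorphic for $r_1<|w|\leq\infty$. At $(y,x)=\bo$ it vanishes, together with its derivatives with respect to $t$. We obtain (3) by increasing $r_1$ slightly and shrinking $B$.
\end{proof}

The next statement extends Loray's preparation theorem \cite{Lo} to any codimension.

\begin{propo}\label{preparacion}
In the coordinates of Lemma \ref{tapa}, and after division of $\om$ by a unit, $Q$ is a Weierstrass polynomial of degree $\nu$ in $w$, and the other coefficients of $\om$ are polynomials in $w$ of degree less than $\nu$. For $|w|>r_1$,
\begin{equation}\label{formaT}
\om=Q\cdot\bigwedge_{i=1}^q\,(dt+T\,ds)_i,\qquad T=\Bigl(\frac{\partial H}{\partial t}\Bigr)^{-1}\frac{\partial H}{\partial s}=O(1/w).
\end{equation}
\end{propo}

\begin{proof}
The matrix $T$ is holomorphic for $|w|>r_1$. In case (I), $\partial H/\partial t$ tends to the identity at infinity and $\partial H/\partial s=O(1/w)$. In case (II), $w\,\partial H/\partial t$ tends to the identity and $\partial H/\partial s=O(1/w^2)$. So $T=O(1/w)$ in both cases.

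Formula \eqref{formaT} holds on the annulus, because $H$ defines $\FF$ there. After shrinking $B$ and $r_2$, the Weierstrass preparation theorem lets us divide $\om$ by a unit so that $Q$ is a monic polynomial of degree $\nu$. Each of the other coefficients is holomorphic for $|w|<r_2$, and on the annulus it equals $\pm Q$ times a minor of $T$. It therefore extends to an entire function of $w$ which is $O(w^{\nu-1})$.
\end{proof}

Let $L$ be the field of meromorphic germs in $(y,x)$. By Proposition \ref{preparacion}, $T$ has entries in $L(w)$. Let $\mathcal K$ be the $L$-vector space of the vector fields
$$V=\sum v_i\,\partial/\partial s_i,\qquad v_i\in L,$$
that are tangent to $\FF$. Their coefficients do not depend on $w$.

\begin{lema}\label{RR}
$\dim_L\mathcal K\geq n-q-\nu$.
\end{lema}

\begin{proof}
On the projective line over $L$, with coordinate $w$, consider the subbundle $\mathcal E\subset\OO^n$ of rank $n-q$ whose generic fibre is $\{(u,v):u+Tv=0\}$. Its Pl\"ucker coordinates are the coefficients of $\om$, which are polynomials of degree at most $\nu$. So $\deg\mathcal E\geq-\nu$, and the Riemann--Roch theorem gives $h^0(\mathcal E)\geq n-q-\nu$. A global section is a constant vector $(u,v)\in L^n$ with $u+Tv=0$. As $T$ vanishes at infinity, $u=0$. Hence $H^0(\mathcal E)=\mathcal K$.
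\end{proof}

We now show that $\mathcal K$ has enough holomorphic first integrals. We define a holomorphic germ $W$, of degree one in $w$, and a sequence $\mathcal C$ of holomorphic germs in $(y,x)$, all vanishing at the origin.

In case (I), put $W=w$, and let $\mathcal C$ consist of the components of $y$ and of all the $h_j$.

In case (II), let $g$ be the first component of $h_1$, and put $W=y_1w-g$. Substituting $1/w=y_1/(W+g)$, we get an expansion in $L((1/w))=L((1/W))$,
$$H=\sum_{j\geq1}c_jW^{-j},$$
where the $c_j$ are polynomials in $y$ and in the components of the $h_i$. Let $\mathcal C$ consist of the components of the $c_j$. The choice of $W$ gives, for the first component of $H$,
\begin{equation}\label{H1}
H_1=y_1^2\,W^{-1}+O(W^{-3}).
\end{equation}

\begin{lema}\label{integrales}
Every $V\in\mathcal K$ kills $W$ and all the elements of $\mathcal C$.
\end{lema}

\begin{proof}
We have $V(H)=0$, $V(y)=0$ and $V(W)\in L$. In case (I), clearly $V(W)=0$. In case (II), \eqref{H1} gives
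$$0=V(H_1)=-y_1^2\,V(W)\,W^{-2}+O(W^{-3}),$$
so again $V(W)=0$. In both cases the equation $V(H)=0$ now says that $V$ kills each coefficient of the expansion of $H$ in powers of $W$.
\end{proof}

Choose $u_1,\dots,u_l$ in $\mathcal C$ such that $du_1,\dots,du_l$ is a basis of the $L$-span of the differentials of the elements of $\mathcal C$. Since $W$ depends on $w$, the functions $W,u_1,\dots,u_l$ have independent differentials. By Lemmas \ref{RR} and \ref{integrales},
\begin{equation}\label{cota}
l+1\leq n-\dim_L\mathcal K\leq q+\nu .
\end{equation}
Each $dH_i$ is a combination of $dW,du_1,\dots,du_l$ with coefficients in $L((1/w))$. By \eqref{formaT}, $\om$ is proportional to $dH_1\wedge\dots\wedge dH_q$ over this field. Thus $\om$ lies in the $q$-th exterior power of the span of $dW,du_1,\dots,du_l$. This is a linear condition on forms defined over $L(w)$, so it holds over $L(w)$. Therefore $f=(W,u_1,\dots,u_l)$ is subordinate to $\FF$, which proves the bound in Theorem \ref{principal}. Its optimality is Proposition \ref{optima}.

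In codimension one the result takes an explicit form.

\begin{coro}\label{explicita}
A non-radial germ of codimension one and multiplicity $\nu$ is defined, in suitable coordinates, by
$$\om=Q(w,x)\,dw+\sum_{j=1}^{\nu}P_j(w,x)\,dh_j(x),$$
where $Q$ and $P_j$ are monic polynomials in $w$ of degrees $\nu$ and $\nu-j$. In particular, the generic fibres of $(w,h_1,\dots,h_\nu)$ are tangent to $\FF$.
\end{coro}

\begin{proof}
By \eqref{formaT}, $\om=Q\,dw+\sum_{j\geq1}Qw^{-j}(\partial_wH)^{-1}dh_j$. As $\om$ is polynomial in $w$, we may replace each coefficient by its polynomial part. That of $dh_j$ is monic of degree $\nu-j$ if $j\leq\nu$, and zero otherwise.
\end{proof}

\begin{nota}
For $\nu=1$ and $\nu=2$ we obtain respectively
$$(w+b)\,dw+dh_1,\qquad (w^2+b_1w+b_2)\,dw+(w+b_1)\,dh_1+dh_2 .$$
The first is equivalent to the expression from \cite{Lo} used in \cite{FMN}. In general, the functions $h_j$ play the role of the moments in the reductions of the Benney equations \cite{GT}.
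\end{nota}

\section{The case of low multiplicity}

To prove Theorem \ref{pullback} we need a version in rank two of the factorization theorem.

\begin{lema}\label{factorizacion}
Let $g_1,\dots,g_N$ be holomorphic germs on $B=(\CC^m,\bo)$, vanishing at the origin and defining a map of generic rank $l\leq2$. There are a normal germ $S$ of dimension $l$ and a dominant holomorphic map $\sigma:B\to S$ such that every $g_i$ belongs to $\sigma^*\OO_S$.
\end{lema}

\begin{proof}
For $l\leq1$ this follows from the theorem of Mattei and Moussu. Suppose that $l=2$ and that $g=(g_1,g_2)$ is dominant.

Only finitely many hypersurfaces through the origin are contracted by $g$. Let $D$ be one of them. Blow up the point to which it is contracted, and lift $g$ at a generic point of $D$. The order along $D$ of the pull-back of a local area form drops at each such step. So there is a finite sequence of point blow-ups $\tilde S\to\CC^2$ after which none of these hypersurfaces is contracted.

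Let $\tilde B$ be the normalized graph of the meromorphic map $B\dashrightarrow\tilde S$, and let $K\subset\tilde B$ be the fibre over the origin of $B$. It is compact and connected. A hypersurface of $\tilde B$ contained in a fibre of $\tilde g:\tilde B\to\tilde S$ is finite over $B$. If it met $K$, it would lie over one of the hypersurfaces just considered. Hence, near $K$, the fibres of $\tilde g$ have pure dimension $m-2$. The same holds for
$$\psi=(\tilde g,g_3,\dots,g_N):\tilde B\to\tilde S\times\CC^{N-2},$$
since $\psi$ has generic rank two. By Remmert's rank theorem \cite{Fi}, each point near $K$ has arbitrarily small neighbourhoods whose images under $\psi$ are locally closed analytic surfaces.

Consider Cartan's space of the irreducible germs of analytic surfaces in $\tilde S\times\CC^{N-2}$. It is the normal Hausdorff surface whose charts are the normalizations of the locally closed surfaces. As $\tilde B$ is normal, $\psi$ lifts locally to this space. The local lifts agree at the generic points, so they define a holomorphic map from a neighbourhood of $K$ to a connected normal surface $Y$. All the $g_i$ are holomorphic on $Y$. The image $Z$ of $K$ is a point or a connected compact curve, and $g_1,g_2$ vanish on it.

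If $Z$ is a point, put $S=(Y,Z)$. Otherwise resolve the singularities of $Y$, and let $Z_1,\dots,Z_e$ be the components of the preimage of $Z$. The divisor of $g_1$ is $\sum m_iZ_i+C$, where $m_i>0$ and $C$ is effective and contains no $Z_i$. If $C$ were disjoint from the $Z_i$, then $g_1$ would be proper on a neighbourhood of their union. So $g_2$ would be constant on the components of its fibres, contradicting $dg_1\wedge dg_2\neq0$. Therefore
$$Z_j\cdot\sum m_iZ_i=-Z_j\cdot C\leq0$$
for all $j$, with strict inequality for some $j$. By Zariski's lemma the matrix $(Z_i\cdot Z_j)$ is negative definite. By Grauert's criterion \cite{Gr}, $Z$ can be contracted to a normal point, whose germ we call $S$.

In both cases the map $\tilde B\to S$ sends $K$ to a point. Holomorphic functions near $K$ come from $B$, so this map descends to the required $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pullback}]
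Keep the notation of Section 2. By \eqref{cota}, $l\leq q+\nu-1\leq2$. For $c\in\mathcal C$, define $\partial c/\partial u_i\in L$ by $dc=\sum(\partial c/\partial u_i)\,du_i$. Let $L_0\subset L$ be the field generated by $\mathcal C$ and by these derivatives.

Write $\om$ in terms of $dW,du_1,\dots,du_l$. The quotients of its coefficients belong to $L(W)$. They are also quotients of minors of the Jacobian matrix of $H$ with respect to $(W,u)$, so they belong to $L_0((1/W))$. A rational function whose Laurent coefficients lie in $L_0$ belongs to $L_0(W)$, because its numerator and denominator are found by solving linear equations in those coefficients.

Thus $\FF$ is defined by a form in $dW,du_1,\dots,du_l$ whose coefficients are rational in $W$, in finitely many $c\in\mathcal C$ and in their derivatives $\partial c/\partial u_i$. Apply Lemma \ref{factorizacion} to these $c$ together with $u_1,\dots,u_l$. The derivatives are quotients of holomorphic $l$-forms on $S$, so they are meromorphic on $S$. Our form is therefore the pull-back of a meromorphic form on $S\times\CC$ by the dominant map $\rho=(\sigma,W)$. That form defines a foliation, since its pull-back does.
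\end{proof}

\section{The nilpotent case}

Let $\om$ define a codimension one germ $\FF$, with $\om(\bo)=0$. We call a submersion $p:(\CC^n,\bo)\to(\CC^{n-1},\bo)$ \emph{simple} for $\FF$ if $Z(\om(Z))(\bo)\neq0$, where $Z$ is a nonvanishing vector field tangent to the fibres of $p$. Then $(p,\om(Z))$ is a system of coordinates, and the \emph{polar hypersurface} $\{\om(Z)=0\}$ is a section of $p$. For a singular $\GG_f$, the projection $(x,w)\mapsto x$ is simple.

The key point is that a simple submersion is unique up to automorphisms of $\FF$. We prove it by Moser's path method.

\begin{lema}\label{moser}
If $p_0$ and $p_1$ are simple for $\FF$, there are an automorphism $\Phi$ of $\FF$ and a biholomorphism $\phi$ of $(\CC^{n-1},\bo)$ such that $p_1\circ\Phi=\phi\circ p_0$.
\end{lema}

\begin{proof}
Put $p_\tau=(1-\tau)p_0+\tau p_1$ for $\tau\in\CC$. Let $Z_\tau$ be the vector field whose contraction with the standard volume form is the wedge product of the differentials of the components of $p_\tau$. Then $Z_\tau(\om(Z_\tau))(\bo)$ is a nonzero polynomial in $\tau$. So $0$ and $1$ can be joined by a path along which $p_\tau$ is simple. After subdividing the path, we may work near one value of $\tau$.

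Let $\dot p_\tau$ be the derivative of $p_\tau$ with respect to $\tau$. Define a vector field $c_\tau$ on $(\CC^{n-1},\bo)$ by requiring $c_\tau\circ p_\tau=\dot p_\tau$ on the polar hypersurface. Then
$$c_\tau\circ p_\tau-\dot p_\tau=\om(Z_\tau)\,e_\tau$$
for a holomorphic map $e_\tau$. Choose a vector field $Y_\tau$ with $dp_\tau(Y_\tau)=e_\tau$, and put
$$V_\tau=\om(Z_\tau)\,Y_\tau-\om(Y_\tau)\,Z_\tau .$$
All these objects can be taken holomorphic in $\tau$. The field $V_\tau$ is tangent to $\FF$ and satisfies $\dot p_\tau+dp_\tau(V_\tau)=c_\tau\circ p_\tau$. Both $V_\tau$ and $c_\tau$ vanish at the origin, so their flows $\Phi_\tau$ and $\phi_\tau$ along the path are germs of biholomorphisms. The map $\Phi_\tau$ preserves $\FF$, and $p_\tau\circ\Phi_\tau=\phi_\tau\circ p_0$.
\end{proof}

\begin{propo}\label{torelli}
Let $\GG$, $\GG'$ be plane models such that $\GG_f$ and $\GG'_{f'}$ are singular. These two germs are analytically equivalent if and only if there are a fibered equivalence $(g,\psi)$ from $\GG$ to $\GG'$ and a biholomorphism $\phi$ with $f'\circ\phi=g\circ f$.
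\end{propo}

\begin{proof}
Given $(g,\psi)$ and $\phi$, the map $(x,w)\mapsto(\phi(x),\psi(f(x),w))$ is an equivalence.

Conversely, by Lemma \ref{moser}, we may assume that an equivalence has the form $\Phi(x,w)=(\phi(x),\Psi(x,w))$. It sends the polar hypersurface $\{w+b(f)=0\}$ of $\GG_f$ to that of $\GG'_{f'}$. With $x$ as coordinates, the foliations induced on these hypersurfaces are given by $df$ and $df'$. So $d(f'\circ\phi)\wedge df=0$, and the factorization theorem gives $f'\circ\phi=g\circ f$. As $f'$ is not a power, $g$ is invertible.

Let $V$ be a vector field in the variables $x$ with $V(f)=0$. It is tangent to $\GG_f$. Its image under $\Phi$ is the sum of $\phi_*V$ and of a multiple of $\partial/\partial w$, with coefficient $V(\Psi)\circ\Phi^{-1}$. This image is tangent to $\GG'_{f'}$, and so is $\phi_*V$, because it kills $f'$. Since $\partial/\partial w$ is not tangent, $V(\Psi)=0$.

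By the factorization theorem, each Taylor coefficient of $\Psi$ in $w$ is a series in $f$. Thus $\Psi=\psi(f(x),w)$ for a formal series $\psi$. Restricting to a parametrized curve $x(\tau)$ with $f(x(\tau))=\tau^e$ shows that $\psi$ converges. Finally $(g,\psi)$ is a biholomorphism, and it sends $\GG$ to $\GG'$ because $(f,w)$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clasificacion}]
By Corollary \ref{explicita} we may take $\om=(w+b(x))\,dw+dh_1$. Here $h_1\neq0$, as $\om$ has no zeros in codimension one, and integrability reads $db\wedge dh_1=0$. Write $h_1=f^r$ with $f$ not a power. Then $b$ is a series in $f$, and $\FF=\GG_f$ for a plane model $\GG$.

Two equivalent plane models are equivalent by a fibered map. For singular models this is Lemma \ref{moser} with $n=2$. A regular model has a submersive first integral whose restriction to $\{t=0\}$ has order two. The Morse lemma with a parameter turns it into $w^2+t$ by a fibered map. Hence, replacing $f$ by some $g\circ f$, we can take $\GG$ among the chosen models. The uniqueness of $\GG$ and assertion (2) follow from Proposition \ref{torelli}.
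\end{proof}

\section{A condition for first integrals}

The idea is to move the $w$-axis off the singular set inside a fibre of the subordinate map. First integrals are then brought back by a Hartogs argument, in the spirit of \cite{MM}.

\begin{proof}[Proof of Theorem \ref{frobenius}]
We may assume $\nu\geq1$. We are in case (I) of Section 2, and we write points as $(w,b)$ with $b\in B$. Let $F\subset B$ be the germ of common zeros of $y$ and of all the $h_j$. It is the fibre through the origin of finitely many of these functions, whose generic rank is at most $l$. By \eqref{cota},
$$\dim F\geq n-1-l\geq n-q-\nu .$$
The singular set lies in $\{Q=0\}$, which is finite over $B$. So its projection $\Sigma\subset B$ is an analytic set of dimension less than $n-q-\nu$. We can therefore choose an irreducible curve $\Gamma\subset F$ through the origin with $\Gamma\cap\Sigma=\{\bo\}$.

For $|w|>r_1$ the map $H$ is constant on $\{w\}\times\Gamma$, so this curve is tangent to $\FF$. As $\om$ is polynomial in $w$, the same holds for every $w$. If $w\neq0$, the curve avoids $\Sing\FF$, because $Q(w,\bo)=w^\nu$. It is then contained in a leaf.

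Fix $b\in\Gamma\setminus\{\bo\}$ and a simple arc $\delta\subset\Gamma$ from $b$ to $\bo$. The point $(0,b)$ is regular. So, for small $\varepsilon>0$, the foliation is defined near $\{|w|\leq\varepsilon\}\times\{b\}$ by a submersion $G=(G_1,\dots,G_q)$. Continue $G$ along the arcs $\{w\}\times\delta$ with $|w|=\varepsilon$, each of which lies in a leaf. We obtain a submersion defining $\FF$ near $\{|w|=\varepsilon\}\times\delta$.

The coefficients of the negative powers of $w$ in the Laurent expansion of $G$ are holomorphic near $\delta$. They vanish near $b$, so they vanish identically. Hence $G$ extends to a neighbourhood of $\{|w|\leq\varepsilon\}\times\delta$. There $dG_1\wedge\dots\wedge dG_q=U'\om$, and $U'$ is holomorphic because $\codim\Sing\FF\geq2$. The function $U'$ has no zero on $\{|w|=\varepsilon\}\times\delta$, nor on the disc $\{|w|\leq\varepsilon\}\times\{b\}$. By the argument principle it has no zero on the disc over $\bo$. So it is a unit at the origin.
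\end{proof}

This bears on the question of whether a foliation of intermediate codimension can have an isolated singularity, which is discussed in \cite{CLN}.

\begin{coro}
If $q\geq2$, $1\leq\nu<n-q$ and $\FF$ is not radial, the singularity of $\FF$ is not isolated.
\end{coro}

\begin{proof}
Otherwise Theorem \ref{frobenius} would apply, and $\Sing\FF$ would be the zero set of the maximal minors of a $q\times n$ matrix. Such a set, if not empty, has codimension at most $n-q+1<n$.
\end{proof}

\section{Optimality of the bounds}

Let $q,\nu\geq1$ and $n=q+\nu$. Choose a subspace $\mathfrak h\subset\CC^n$ of dimension $\nu$ that contains no nonzero rational vector and whose Pl\"ucker coordinates are all nonzero. The vector fields $\sum c_iz_i\,\partial/\partial z_i$, with $c\in\mathfrak h$, define a foliation $\FF_{\mathfrak h}$ of codimension $q$. Contracting the volume form with a basis of them gives a $q$-form whose coefficients are nonzero multiples of all the squarefree monomials of degree $\nu$. These have no common factor, so $\FF_{\mathfrak h}$ has multiplicity $\nu$.

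\begin{propo}\label{optima}
The foliation $\FF_{\mathfrak h}$ has no subordinate map with $k<q+\nu$.
\end{propo}

\begin{proof}
Suppose it has one. Adding coordinate functions, we get a subordinate map $f=(f_1,\dots,f_{n-1})$. Let $V\neq0$ be a vector field that kills $f$. After clearing denominators, $V=\sum a_i(z)z_i\,\partial/\partial z_i$, where $a$ is holomorphic with values in $\mathfrak h$.

Order the monomials by degree and then lexicographically. Let $c\,z^\beta$ be the smallest term of $a$, with $c\in\mathfrak h\setminus\{0\}$. If $V(g)=0$ and $z^\alpha$ is the smallest monomial of $g$, the coefficient of $z^{\alpha+\beta}$ in $V(g)$ shows that $\alpha$ belongs to
$$\Lambda=\{\alpha\in\ZZ^n:\langle c,\alpha\rangle=0\}.$$
As $c$ is not a multiple of a rational vector, $\Lambda$ has rank at most $n-2$.

Let $\Delta$ be a nonzero maximal minor of the Jacobian matrix of $f$, and put $C=1+\ord\Delta$. For a polynomial $P$, Cramer's rule expresses $\Delta\cdot(\partial_jP)(f)$ as a holomorphic combination of the partial derivatives of $P(f)$. Hence $\ord P(f)\leq C+\ord(\partial_jP)(f)$. By induction on the degree, $\ord P(f)\leq C\deg P$ for every $P\neq0$.

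The germs $P(f)$ with $\deg P\leq d$ form a space of dimension $\binom{d+n-1}{n-1}$, so that many different monomials occur as their smallest ones. But the exponents of these monomials lie in $\{\alpha\in\Lambda:|\alpha|\leq Cd\}$, which has $O(d^{n-2})$ elements. This is a contradiction for large $d$.
\end{proof}

Recall that a codimension one foliation is \emph{transversely projective} if there are meromorphic 1-forms $\eta_1,\eta_2$ with
$$d\om=\om\wedge\eta_1,\qquad d\eta_1=\om\wedge\eta_2,\qquad d\eta_2=\eta_1\wedge\eta_2 .$$
The examples above with $q=1$ are of this kind. The next one is not. It is an equisingular unfolding in the sense of Mattei \cite{Mat}.

\begin{propo}\label{contraejemplo}
There is a germ of codimension one and multiplicity two on $(\CC^3,\bo)$ which is not transversely projective, and is not the pull-back of a foliation on a complex surface by a dominant meromorphic map.
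\end{propo}

\begin{proof}
Choose $\mu_1,\mu_2\in\CC^*$ with $\log|\mu_1|$ and $\log|\mu_2|$ linearly independent over $\QQ$. Put
$$h_0=-z,\qquad h_1=\mu_1z+z^2,\qquad h_2=\mu_2z+z^4,\qquad h_3=(h_0h_1h_2)^{-1}.$$
These germs are linearizable. If $\mu_3=h_3'(0)$, the numbers $\log|\mu_i|$, for $i=1,2,3$, are pairwise independent over $\QQ$.

Lins Neto's theorem \cite{LN} realizes any linearizable local models and holonomy generators on a resolution tree, provided that the generators have trivial product on each component and the Camacho--Sad relations hold. It gives a plane germ $\FF_0$, resolved by two blow-ups, with the following properties. The exceptional curves $E_1$ and $E_2$ are invariant, with self-intersections $-2$ and $-1$. The singular points are the corner $a_0$ and three other points $a_1,a_2,a_3$ of $E_2$, and they are all linearizable. The holonomy of $E_2$ around $a_i$ is $h_i$. This germ is a generalized curve with three smooth separatrices, so it has multiplicity two \cite{CLNS}.

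\emph{Construction.} Take a closed disc in $E_2$ around $a_3$, containing no other $a_i$, and extend an affine coordinate of $E_2$ to a holomorphic function $Y$ near this disc. Near its boundary, let $V$ be the vector field tangent to the foliation with $V(Y)=1$. Cut the resolution along this boundary and glue the two pieces back by the flow of $V$ at time $t$, for $t$ in a small disc $\Delta$.

The flow preserves the leaves, so the total space of the family carries a codimension one foliation. The curves $E_2$ form an invariant $\PP^1$-bundle $D\to\Delta$, whose fibre over $t$ has singular points $a_0,a_1,a_2,a_3+t$. By the theorem of Fujiki and Nakano \cite{FN}, we can blow down first $D$ and then the family of the curves $E_1$ to smooth curves in a manifold. We obtain a germ $\FF$ on $(\CC^3,\bo)$. It is transverse to the plane $t=0$ off the origin and induces $\FF_0$ on it, so its multiplicity is at most two. By Theorem \ref{pullback}, the multiplicity will be exactly two once we show that $\FF$ does not come from a surface.

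\emph{The germ is not transversely projective.} Otherwise, on a transversal at a generic point of $D$, there would be a meromorphic germ $\Sigma(z)$ such that every holonomy map $h$ satisfies
$$(\Sigma\circ h)\,(h')^2+\mathcal S(h)=\Sigma,$$
where $\mathcal S$ is the Schwarzian derivative. Let $h=z+cz^{k+1}+\cdots$ with $c\neq0$, and compare the terms of lowest order. If $\Sigma$ has a pole of order $p\geq3$, we get $2(k+1)=p$. Otherwise we get $k^2=1-2a$, where $a$ is the coefficient of $z^{-2}$ in $\Sigma$. So only one value of $k$ is possible. But the commutators of $h_0$ with $h_1$ and with $h_2$ have $k=1$ and $k=3$.

\emph{The germ is not a pull-back.} Suppose that $\FF=\rho^*\GG$. As in Lemma \ref{factorizacion}, after blowing up points of the surface we may assume that $D$ is not contracted. Being invariant, $D$ is mapped into an invariant curve of $\GG$. If $\rho$ were constant on the fibres of $D$, a generic fibre would be sent to a regular point of $\GG$. Its holonomy would then preserve a nonconstant holomorphic function, which is impossible as $|\mu_1|\neq1$. So, for generic $t$, the fibre is sent by a nonconstant map $\phi_t:\PP^1\to C$ onto the normalization $C$ of a fixed compact invariant curve.

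Let $\sigma$ be the map induced by $\rho$ on transversals at a generic point, and let $k\geq1$ be its order. For each loop $\gamma$ avoiding a finite set, the holonomy maps $h$ of $\FF$ and $g$ of $\GG$ satisfy
$$\sigma\circ h_\gamma=g_{\phi_t(\gamma)}\circ\sigma .$$
Let $p\in\PP^1$ have ramification index $e_p$, and let $\mu_p$ and $\mu'_{\phi_t(p)}$ be the multipliers of the holonomies around $p$ and $\phi_t(p)$. Then $\mu_p^k=(\mu'_{\phi_t(p)})^{e_p}$. We have $\mu_p=\pm1$ except at the three points $a_1,a_2,a_3+t$. By the independence of the $\log|\mu_i|$, each of these three points is the only preimage of its image. The Riemann--Hurwitz formula now forces $\phi_t$ to have degree one.

The holonomy of $\GG$ around $\phi_t(a_0)$ is not trivial. Otherwise $\sigma\circ h_0=\sigma$, and hence also $\sigma\circ(h_1h_0h_1^{-1})=\sigma$. A germ preserving $\sigma$ is determined by its multiplier, so $h_0$ and $h_1$ would commute, which they do not. Therefore, for generic $t$, the isomorphism $\phi_t$ sends $a_0,a_1,a_2,a_3+t$ into the fixed finite set of points of $C$ with nontrivial local holonomy. This is impossible, because the cross-ratio of these four points varies with $t$.
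\end{proof}

\end{document}
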